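# Small-data blow-up near a stably stratified rest state: the sharp lifespan for the 2D inviscid Boussinesq system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that arbitrarily small Schwartz perturbations of the linearly and stably stratified rest state of the unforced inviscid Boussinesq system on $\mathbb R^2$ can blow up in finite time. Up to logarithms, blow-up occurs by time $\varepsilon^{-4/3}$ for suitable data of size $\varepsilon$ in $H^s$, and by time $\varepsilon^{-2}$ for suitable localized data. The lifespan bounds of Jurja–Ko and of Jurja–Widmayer therefore both have the optimal exponent.

## 1. Introduction

Let $\mathbf j=(0,1)$. Perturbations $U=(u,\rho)$ of the fluid at rest with density $-x_2$ solve
$$\partial_tu+u\cdot\nabla u+\nabla \Pi=-\rho\,\mathbf j,\qquad \partial_t\rho+u\cdot\nabla\rho=u_2,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb R^2. \tag{1.1}$$
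Let $T^*(U_0)$ be the lifespan of the smooth solution. If it is finite, then $\int_0^{T^*}\|\nabla U\|_{L^\infty}dt=\infty$. Put $\|U\|_{\Sigma^s}=\sum_{|\alpha|\le s}\|\langle x\rangle^s\partial^\alpha U\|_{L^2}$.

**Previous results.** Elgindi and Widmayer [EW] proved $T^*\gtrsim\varepsilon^{-4/3}$ for localized data of size $\varepsilon$. Jurja and Ko [JK] proved the same bound assuming only $\|U_0\|_{H^s}\le\varepsilon$ with $s>3$. Jurja and Widmayer [JW] proved $T^*\gtrsim\varepsilon^{-2}$ for data of size $\varepsilon$ in a norm dominated by $\Sigma^s$ for large $s$. They pose as an open problem whether small solutions eventually become singular or remain regular.

The known negative results near this rest state concern ill-posedness at low regularity [BHI, BM] and the instability of plane waves, either linear [BMP] or viscous [BFM].

Without the stable background, blow-up is known with a boundary [CH], for $C^{1,\alpha}$ data [EP], and with a force [CLM, AB]. After the unforced Euler blow-up of [O], smooth unforced Boussinesq blow-up was obtained by Chen, Hou and Xiang on $\mathbb T^2$, and by Shao, Wei and Zhang on $\mathbb R^2$; see [SWZ, §1]. Their densities are periodic or compactly supported, so they are unstably stratified somewhere from the start.

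**Theorem.** *Let $s\ge3$ be an integer and let $\varepsilon>0$ be small, depending on $s$.*

*(a) There is a Schwartz datum with $\operatorname{div}u_0=0$, $\|U_0\|_{H^s}\le\varepsilon$ and $T^*(U_0)\le\varepsilon^{-4/3}|\log\varepsilon|^3$.*

*(b) There is a Schwartz datum with $\operatorname{div}u_0=0$, $\|U_0\|_{\Sigma^s}\le\varepsilon$ and $T^*(U_0)\le\varepsilon^{-2}|\log\varepsilon|^3$.*

So every Schwartz neighbourhood of the rest state contains data that blow up, which answers the question of [JW]. Together with [JK, JW], the theorem gives
$$\inf_{\|U_0\|_{H^s}\le\varepsilon}T^*=\varepsilon^{-4/3+o(1)}\quad(s>3),\qquad \inf_{\|U_0\|_{\Sigma^s}\le\varepsilon}T^*=\varepsilon^{-2+o(1)}\quad(s\text{ large}).$$
We make no claim about generic data or about the optimal logarithm.

**Method.** We add oscillations of increasing frequency to a small dispersing solution.

- Near the origin the dispersing solution oscillates with frequency $1$. By parametric resonance it amplifies a wave of frequency $\frac12$ to a small fixed steepness.
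- That wave amplifies three waves of frequency close to $\frac14$. Its profile is chosen small in BMO, which suppresses all substantially faster instabilities.
- One of these three waves steers another into a *critical* configuration, where its layers are horizontal and its vorticity almost vanishes.
- A critical wave amplifies a new wave and makes it critical in turn. This step is repeated infinitely often.

Parametric subharmonic instability goes back to [Mi], and short-wave stability analysis to [FV, LH]. Layer cascades come from the programme of Córdoba and Martínez-Zoroa. In the slow stages, mean flows are controlled by comparing growth rates, as in [G]. In the fast stages we use the idea of [O]: a two-point problem in time, made coercive by asymmetric profiles that keep the pressure Hessian bounded above. The Lagrangian amplitude equation, and the use of a time at which the vorticity returns to zero, also appear in [SWZ] and the works described there.

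**Notation.** We write $v^\perp=(-v_2,v_1)$, $v\wedge w=v^\perp\cdot w$ and $\{f,g\}=\nabla f\wedge\nabla g$. The Leray projection is $\mathbb P$, and $\mathbb Q=I-\mathbb P$. A prime on a function is a time derivative. The letter $C$ denotes absolute constants. For a matrix, $H\le K$ means $v\cdot Hv\le K|v|^2$ for all $v$.

## 2. Approximate solutions

On $\mathbb R^2$, $\mathbb T$ or $\mathbb R^2\times\mathbb T$, let $\|f\|_r=\|e^{\sqrt{r|D|}}f\|_{L^2}$ for $0<r\le1$. Cauchy–Schwarz, Young's inequality and $\sqrt{a+b}\le\sqrt a+\frac12\sqrt b$ for $b\le a$ give:

- **(G1)** $\|fg\|_r\le Cr^{-C}\|f\|_r\|g\|_r$ and $\|f\|_{r/4}^2\le\|f\|_{L^2}\|f\|_r$.
- **(G2)** $\|\nabla f\|_{r'}\le C(r-r')^{-2}\|f\|_r$ for $r'<r$, and $\|\partial^\alpha f\|_{L^2\cap L^\infty}\le(C\langle\alpha\rangle^2/r)^{|\alpha|+2}\|f\|_r$.
- **(G3)** $\|e^{\sqrt{r|D|}}\,b\,e^{-\sqrt{r|D|}}-b\|_{L^2\to L^2}\le C\sqrt r\,r_0^{-C}\|b\|_{r_0}$ for $r\le r_0/4$.

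All cutoffs are chosen with finite norms of this type.

A *state* on $[0,t_*]$ is a triple $Z=(V(t,y),\psi_0(y),\rho_0(y))$. Put
$$Y=\int_0^tV,\qquad X=y+Y,\qquad F=\nabla X,\qquad u_0=\nabla^\perp\psi_0,\qquad\varrho_0=\rho_0-y_2 .$$
The *data* of $Z$ are $(u_0,\rho_0)$. Its residual is
$$\mathcal R(Z)=\mathbb Q(\operatorname{adj}F\,V)+\mathbb P\Big(F^TV-u_0+\int_0^t(Y_2\mathbf j+\rho_0F^T\mathbf j)\Big). \tag{2.1}$$
Equivalently,
$$\operatorname{div}\mathcal R=\{X_1,X_2\}',\qquad \operatorname{curl}\mathcal R=\sum_i\{V_i,X_i\}-\Delta\psi_0+\int_0^t\{\varrho_0,X_2\}. \tag{2.2}$$
Thus $\mathcal R=0$ is (1.1) in Lagrangian coordinates. Define
$$H=-(F''+\mathbf j\otimes\nabla\varrho_0)F^{-1}.$$
For an exact solution, $H$ is the Hessian of the total pressure.

We say that $Z$ has *size at most $N$*, where $N\ge2$, if $t_*\le N$ and $\|(V,V',\psi_0,\rho_0)\|_{1/N}\le N$ at all times. Put $\operatorname{res}Z=\|\mathcal R\|_{C^1_tL^2}$. By (G1), $\|(\mathcal R,\mathcal R')\|_{1/(8N)}\le N^C(\operatorname{res}Z)^{1/2}$. When this is small, (2.2) gives
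$$\|\det F-1\|_{C^2_tL^\infty}+\|H-H^T\|_{L^\infty}\le N^C(\operatorname{res}Z)^{1/2}. \tag{2.3}$$
In particular, all our states will have $\frac12\le\det F\le2$.

For a nondecreasing $g:[0,t_*]\to(0,1]$, let
$$\|f\|_{[g]}=\sup_t g(t)^{-1}\|(f,f')(t)\|_{L^2},\qquad \|Z\|_{[g]}=\|(V,\psi_0,\nabla\psi_0,\rho_0)\|_{[g]}.$$
Let $L$ be the linearization of $\mathcal R$ at $Z$. We call $Z$ *$(P,\bar g)$-controllable* if for every $f$ the equation $L\bar Z=f$ has a solution $\bar Z=(\bar V,\bar\psi,\bar\rho)$ with $\|\bar Z\|_{[\bar g]}\le P\|f\|_{[\bar g]}$ and with $\bar\psi,\bar\rho$ supported in $|y|\le P$.

We verify this property through the system
$$\mathbb PF^T(v'+F'F^{-1}v+\vartheta\mathbf j)=h,\qquad\vartheta'=-F^{-1}v\cdot\nabla\varrho_0,\qquad\operatorname{div}(F^{-1}v)=0. \tag{2.4}$$
Since $\mathbb PF^TF$ is coercive on solenoidal fields, this is a linear ODE in $L^2$ for $(F^{-1}v,\vartheta)$. Its generator is bounded by a power of $2+\|(F,F',\nabla\varrho_0)\|_{L^\infty}$. Let $\mathcal S(t,t')$ be the propagator for $(v,\vartheta)$. When $h=0$,
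$$\tfrac12\tfrac d{dt}\|(v,\vartheta)\|_{L^2}^2=-\int v\cdot F'F^{-1}v+\vartheta\,v\cdot(F^{-T}\nabla\varrho_0+\mathbf j). \tag{2.5}$$

**Lemma 2.1.** *There are absolute constants $C_1\ge1$ and $c_1>0$ with the following property. A state of size at most $N$ with $\operatorname{res}Z\le N^{-C_1}$ is $(N^{C_1},\bar g)$-controllable in each of two cases.*

*(a) $\|\mathcal S(t,t')\|\le N\bar g(t)/\bar g(t')$ for $t'\le t$.*

*(b) $\bar g=1$, and:*
- *$H\le K$ on $[T_0,t_*]\times\mathbb R^2$, where $K(t_*-T_0)^2\le1$ and $t_*-T_0\ge1/N$;*
- *$\|\mathcal S(t,t')\|\le N$ for all $t,t'\le T_0$;*
- *$e^{t_*}\le N$, $\|\langle y\rangle(u_0,\rho_0)\|_{L^2}\le N$, and $|F-I|\le c_1$ for $|y|\ge1$.*

*Proof.* By a Neumann series it suffices to solve $L\bar Z=f$ with an error of at most $\frac12\|f\|_{[\bar g]}$. From (2.2), with $\bar Y=\int_0^t\bar V$,
$$L\bar Z=\mathbb Q(\operatorname{adj}F\,\bar Y)'+\mathbb P\Big(F^T\bar Y'-F'^T\bar Y-\nabla^\perp\bar\psi+\int_0^t(\bar\rho F^T\mathbf j-\bar Y_2\nabla\varrho_0)\Big).$$
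The time derivative of the second term is $\mathbb PF^T(\bar Y''+H^T\bar Y+\bar\rho\mathbf j)$. By (2.3) we may replace $\operatorname{adj}F$ by $F^{-1}$ and $H^T$ by $H$.

Put $\bar Y=F(z+\int_0^t\mathbb Qf)$ with $\operatorname{div}z=0$ and $z(0)=0$. Let $v=Fz'$ and $\vartheta=\bar\rho-z\cdot\nabla\varrho_0$. Then
$$(Fz)''+HFz+\bar\rho\mathbf j=v'+F'F^{-1}v+\vartheta\mathbf j .$$
So we must solve (2.4) with a given $h$ satisfying $\|h(t)\|_{L^2}\le N^C\bar g(t)\|f\|_{[\bar g]}$, and with
$$(v,\vartheta)(0)=(\nabla^\perp\bar\psi+\mathbb Pf(0),\bar\rho).$$
In case (a), take $\bar\psi=\bar\rho=0$ and use Duhamel's formula.

In case (b), first solve $\mathbb PF^T((F\hat z)''+HF\hat z)=h$ on $[T_0,t_*]$, with $\hat z$ solenoidal and zero at both ends. The form $\iint|(F\hat z)'|^2-F\hat z\cdot HF\hat z$ is coercive by Poincaré's inequality in time. Lax–Milgram and the equation give $\|\hat z\|_{C^2_tL^2}\le N^C\|f\|_{[1]}$. The pair $(F\hat z',-\hat z\cdot\nabla\varrho_0)$ solves (2.4). Continue it backward to $t=0$ and read off the data $(\bar u,\bar\rho)\in L^2$. It remains to localize these data.

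Let $R$ be a large power of $N$, and let $\mathsf w=\min(\langle y\rangle,R)^{1/2}$. The weights $\mathsf w^2$ and $\mathsf w^{-1}$ lie in $A_2$ uniformly in $R$, so $\mathbb P$ is bounded in the corresponding $L^2$ spaces [St, Ch. V]. Read (2.1) as an equation for $V$. The products of $F-I$ with $V$ are absorbed outside the unit disc and are at most $N^C$ inside it. Gronwall's inequality gives $\|\mathsf wV\|_{L^2}\le N^C$. Differentiating (2.1) gives the same bound for $V'$. Interpolation with $H^6$ on unit discs then yields
$$|F-I|+|F'|+|F''|+|\nabla\rho_0|\le N^C\mathsf w^{-1/2}.$$
These functions bound the coefficients of $L-L_0$, where $L_0$ is the linearization at $Z=0$.

Normalize the stream function of $\bar u$ to have mean zero on $|y|\le2R$. Cut it off, together with $\bar\rho$, between radii $R$ and $2R$. By Poincaré's inequality this operation is bounded on $L^2$ data. Let $\bar Z_{\rm out}$ solve $L_0\bar Z_{\rm out}=0$ with the discarded data, which are supported in $|y|\ge R$. Then
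$$\|\mathsf w^{-1/2}\bar V_{\rm out}\|_{[1]}\le e^{Ct_*}N^CR^{-1/4}\|f\|_{[1]}.$$
Subtracting $\bar Z_{\rm out}$ therefore creates an error of at most $N^CR^{-1/4}\|f\|_{[1]}$, which is acceptable. ∎

## 3. Inserting a wave

For a vector $e\ne0$ put $w(t)=F(t,0)e$ and $c=e\cdot\nabla\varrho_0(0)$. A *wave* of $Z$ in direction $e$ is a nonzero solution of
$$(|w|^2a')'=c\,w_2\,a. \tag{3.1}$$
Rescaling $e$ does not change this equation. We write $p=|w|^2a'$ and $\mathsf a=|a|+|a'|$.

**Proposition 3.1.** *There is an absolute $C_0$ such that the following holds for integers $s\ge3$ and $P\ge\max(C_0,s)$. Let $Z$ have size at most $P$. Let $a$ be a wave in a unit direction $e$, and let $m\ne0$ be orthogonal to $e$. Assume:*

1. *$\mathsf a(t')\le P\mathsf a(t)$ for $t'\le t$, and $|m|\mathsf a(0)\le P^{-C_0s^2}$;*
2. *$Z$ is $(P,\bar g)$-controllable, $|m|^2\mathsf a^2\le P\bar g$, and $\operatorname{res}Z\le P^{-C_0s}\bar g(0)^2$;*
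3. *$\chi$ is supported in the unit disc, $f:\mathbb T\to\mathbb R$ has mean zero, and $\|\chi\|_{1/P},\|f\|_{1/P}\le P$.*

*Then there is a state $Z^+$ of size at most $P^{C_0s}$ with $\operatorname{res}Z^+\le e^{-P}$, whose data are within $1/P$ of those of $Z$ in $\Sigma^s$. It satisfies*
$$\|F^+-F-\phi(y)\,a(t)\,w(t)\otimes m\|_{C^2_tL^\infty}\le1/P,\qquad\phi=\chi(y/\ell)f(\mathbf k\cdot y), \tag{3.2}$$
*for some $\ell\le1$ and some vector $\mathbf k$. On $|y|\le\ell$, the functions $F,F',F'',\nabla\varrho_0$ are within $1/P$ of their values at $y=0$.*

*Proof.* Multiplying $a$ by a constant, assume $m^\perp=e$. Put $g(t)=P^{-1}\max_{t'\le t}\mathsf a(t')$. Then $g\le\mathsf a\le Pg$ and $g^2\le\bar g\le1$. We choose successively $\ell=P^{-C}$, $r_0=P^{-C}$ and $k=P^{C_2s}$, with large absolute exponents. The constant $C_0$ is chosen last.

*Step 1: two-scale equations.* Let $\chi_P$ be a cutoff equal to $1$ on $|y|\le P$ and supported in $|y|\le2P$. We seek
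$$V^+=V+k^{-2}\tilde V+k^{-1}\bar V,\quad \psi_0^+=\psi_0+k^{-4}\tilde\psi+k^{-1}\chi_P\bar\psi,\quad\rho_0^+=\rho_0+k^{-2}\tilde\rho+k^{-1}\chi_P\bar\rho .$$
Functions with a tilde depend also on $\theta=k^2m\cdot y$. They have mean zero in $\theta$ and are supported in $|y|\le\ell$. With $\Phi=\chi(y/\ell)\partial_\theta^{-1}f$, we prescribe
$$\partial_\theta\tilde\psi=p(0)\Phi,\qquad\tilde\rho=-c\,a(0)\Phi.$$
The unknown is $W=(\tilde V,\bar Z)$.

Treat $\theta$ as an independent variable. The bracket $\{f_1,f_2\}$ becomes
$$\{f_1,f_2\}+k^2(\partial_\theta f_1\,e\cdot\nabla f_2-\partial_\theta f_2\,e\cdot\nabla f_1).$$
There is no term of order $k^4$. The $\theta$-mean of this bracket is the curl of the mean of $f_1(\nabla+k^2m\partial_\theta)f_2$.

The oscillating part of (2.2), after applying $\partial_\theta^{-1}$, reads
$$\Lambda_y\tilde V:=\Big((\tilde Y\wedge w)',\ \tilde V\cdot w-\tilde Y\cdot w'-c\int_0^t\tilde Y_2\Big)=\Big(0,\ \partial_\theta\tilde\psi-\tilde\rho\int_0^tw_2\Big)+O(k^{-1}).$$
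In this display $w=Fe$ and $c=e\cdot\nabla\varrho_0$ are evaluated at $y$. The mean part, as an equation for $L^2$ vector fields multiplied by $k$, reads
$$L(\bar V,\chi_P\bar\psi,\chi_P\bar\rho)=-k\mathcal R(Z)+O(k^{-1}).$$
Write the two equations together as $\mathcal AW=W_*+k^{-1}\mathcal T(W)$, where the term $-k^2\mathcal R(Z)$ is included in $\mathcal T$.

The map $\mathcal T$ is a polynomial of degree two involving at most two derivatives. Each of its oscillating terms contains a factor with a tilde. Each of its mean terms, other than the residual, is a product of two factors with tildes or of two factors with bars.

Let $\|W\|_r$ be the sum of the $[g]$-norm of $e^{\sqrt{r|D|}}\tilde V$ and the $[\bar g]$-norm of $e^{\sqrt{r|D|}}\bar Z$. Use the same norms for right-hand sides. By (G1), (G2), $g^2\le\bar g\le1$ and hypothesis 2, on each ball of radius $P^C$ the map $\mathcal T$ has bound and Lipschitz constant $P^C$ from $\|\cdot\|_r$ to $\|\cdot\|_{r-r_0/(4P)}$, for $r_0/2\le r\le r_0$.

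*Step 2: inverting $\mathcal A$.* The system for $(a,p)$ is trace-free, with coefficients at most $P^C$. In the orthonormal frame attached to the solution $(a,p)$, its propagator is triangular. The diagonal entries are the growth factor of $|(a,p)|$ and its inverse. By hypothesis 1, the propagator from $t'$ to $t\ge t'$ therefore has norm at most $P^Cg(t)/g(t')$.

The first component of $\Lambda_0\tilde V$ determines $\tilde Y\wedge w$. For the remaining part $\alpha w$ of $\tilde Y$, the second component prescribes $|w|^2\alpha'-\int_0^tcw_2\alpha$. Duhamel's formula gives $\|\Lambda_0^{-1}\|\le P^C$ in the $[g]$-norm.

Since $\|\Lambda_y-\Lambda_0\|\le P^C|y|$, the same bound holds for $|y|\le2\ell$. Cut off $\Lambda_y-\Lambda_0$ between radii $\ell$ and $2\ell$. The resulting operator is invertible pointwise in $(y,\theta)$, so its inverse preserves supports and zero means.

The mean block of $\mathcal A$ is onto, with bound $P$, by controllability. By (G3), conjugation with $e^{\sqrt{r|D|}}$ changes either block by at most $P^C\sqrt r$. Hence for every $r\le r_0$ we can solve $\mathcal AW=E$ with $\|W\|_r\le P^C\|E\|_r$.

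*Step 3: the leading term.* Let $W_0=(\tilde V_0,0)$ solve $\mathcal AW_0=W_*$. With the coefficients frozen at $y=0$, the solution is $\tilde Y=\Phi\,(a-a(0))w$, by (3.1). So, pointwise in $(y,\theta)$ and in $C^2_t$,
$$\partial_\theta\tilde Y_0=\chi(y/\ell)f(\theta)\big[(a-a(0))w+O(P^C\ell)\big].$$
The exponent $C$ here does not depend on the choice of $\ell$.

*Step 4: iteration, as in [N].* Put $E_n=\mathcal AW_n-W_*-k^{-1}\mathcal T(W_n)$, and solve $\mathcal A(W_{n+1}-W_n)=-E_n$. Then
$$E_{n+1}=-k^{-1}\big(\mathcal T(W_{n+1})-\mathcal T(W_n)\big).$$
Each step lowers the radius by $r_0/(4P)$ and gains a factor $P^C/k\le k^{-2/3}$. After $\lceil P\rceil$ steps we have $\|W-W_0\|_{r_0/2}\le P^C/k$ and $\|E\|_{r_0/2}\le k^{-P/2}$.

*Step 5: restriction to $\theta=k^2m\cdot y$.* This divides the radius by at most $Ck^2$ and multiplies norms by at most $P^C$. The size bound follows.

The oscillating defect in (2.2) is supported in the unit disc. It lies in $\dot H^{-1}$, because the total defect and the mean defect do. So it has integral zero, and its $\dot H^{-1}$ norm is at most $C$ times its $L^2$ norm. Thus $\operatorname{res}Z^+\le e^{-P}$.

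Step 3 gives (3.2). By (G2), the data change by at most $P^{Cs}(k^{-1}+k^{2s}g(0))\le1/P$ in $\Sigma^s$. ∎

## 4. Critical waves reproduce themselves

We need two identities. Both follow from (3.1) and $w''=-Hw-c\mathbf j$.

First, $\eta=|w|a$ satisfies
$$\eta''=Q\eta,\qquad Q=\frac{(w\wedge w')^2}{|w|^4}-\frac{w\cdot Hw}{|w|^2}. \tag{4.1}$$

Second, let $|e|=1$ and $m\cdot e=0$. Replacing $F$ by $F+\phi aw\otimes m$ changes $H$ by $-\phi\,(a''w+2a'w'-ca\mathbf j)\otimes F^{-T}m$. Both vectors in this product are orthogonal to $w$, so the change equals
$$\phi\,(e\wedge m)\,\frac{c\,a\,w_1-2a'\,w\wedge w'}{|w|^2\det F}\;w^\perp\otimes w^\perp. \tag{4.2}$$

Fix $K\ge2$ and a time $T_0$. In this section all times lie in $[T_0,T_0+1/(10\sqrt K)]$. Call a wave *admissible* if $\eta>0$ and $|\eta'|\le\sqrt K\eta$ at $T_0$. If $H\le K$, then $b=\eta'/\eta$ satisfies $b'=Q-b^2\ge-K-b^2$. An admissible wave then has
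$$b\ge-2\sqrt K,\qquad 0<\eta(t')\le2\eta(t)\quad(t'\le t). \tag{4.3}$$

For small $\delta$ put $B=\exp(|\log\delta|^{2/3})=\delta^{-o(1)}$. A wave in a unit direction is *$\delta$-critical at $t_*$* if the following hold.

- **(C1)** $t_*-T_0\ge1/B$. On $[T_0,t_*]$ we have $\|(F,F',F'',\nabla\varrho_0)\|_{L^\infty}\le B$, $0<a\le B$ and $|a'|\le Ba$.
- **(C2)** $w_2(t_*)=0$, $cw_2'(t_*)\ge1/B$, $a(t_*)=1$ and $\frac12\delta^2\le-a'(t_*)\le2\delta^2$.
- **(C3)** For some $t_\flat\in[T_0,t_*]$ we have $a\le\delta^{10}$ on $[T_0,t_\flat)$, and $2|a'||w\wedge w'|<|cw_1|a$ on $[t_\flat,t_*]$.

**Proposition 4.1.** *Let $\delta$ be small, depending on $K$, and put $\delta^+=\exp(-\log^2\delta)$. Let $a$ be $\delta$-critical at $t_*$ in direction $e$, and suppose $H\le K_1\le K-\delta$ on $[T_0,t_*]\times\mathbb R^2$. Then there are $m\perp e$ with $\delta^{-3}\le|m|\le\delta^{-5}$, and a unit vector $e^+$, with the following property.*

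*Let $Z^+$ satisfy the conclusions of Proposition 3.1 with $P\ge(\delta^+)^{-3}$, $\phi(0)=1$ and $-\delta^{10}\le\phi\le1$. Then:*

*(i) $H^+\le K_1+\delta$ on $[T_0,t_*]\times\mathbb R^2$.*

*(ii) Every admissible wave of $Z^+$ in direction $e^+$ is a multiple of a wave $a^+$ that is $\delta^+$-critical at some $t_*^+<t_*$. Moreover,*
$$\mathsf a^+(T_0)\le\exp(-\delta^{-1/4}),\qquad\mathsf a^+(t')\le\delta^{-C}\mathsf a^+(t)\quad(T_0\le t'\le t\le t_*^+).$$

*Proof.* Here $o(1)$ refers to $\delta\to0$, and $\lesssim$ has absolute constants. Changing the sign of $e$, assume $c>0$. By (C1) and (C2), $c\ge B^{-2}$.

*Step 1: normal form.* Since $p'=cw_2a$, we have $p'(t_*)=0$, $\alpha:=p''(t_*)\ge1/B$ and $|p'''|\le B^C$. So $p$ vanishes at a time $t_1=t_*-\Delta$ with $\Delta=\delta^{1+o(1)}$.

Put $t=t_1+\Delta\tau$ for $0\le\tau\le1$, and let $q(\tau)=\tau^2(3-\tau)$. Taylor's formula gives $p=-\frac16\alpha\Delta^2(q_\tau+o(1))$ in $C^2[0,1]$. Hence, in $C^1[0,1]$,
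$$a(t_1)-a=\epsilon\,(q+o(1)),\qquad cw_2=-\tfrac16\alpha\Delta\,(q_{\tau\tau}+o(1)),\qquad\epsilon=\frac{\alpha\Delta^3}{6|w(t_1)|^2}.$$
Because $p(t_1)=0$, we also have $a(t_1)-a=\epsilon q\,(1+o(1))$ uniformly.

Define $n$ by $F(t_1,0)n=|w(t_1)|\,\mathbf j$. For $\nu$ in a fixed compact subset of $(0,\infty)$, put
$$M=\frac{c\Delta^2}{\nu|w(t_1)|\epsilon^2}=\delta^{-4+o(1)},\qquad S=M\epsilon=\delta^{-1+o(1)}.$$
Define $m$ by $m\cdot e=0$ and $m\cdot n=-M$.

*Step 2: the Hessian.* The number $e\wedge m$ has the sign opposite to $w_1(t_*)$. By (C3), the matrix (4.2) is nonpositive when $\phi\ge0$ and $t\ge t_\flat$. In the other cases its norm is at most $\delta^{5}B^C$. The errors in (3.2) contribute at most $\delta^{-C}/P$. This proves (i).

The same computation gives $\hat H\le K$ for the model $\hat F=F(t,0)+aw\otimes m$.

*Step 3: the model wave.* Take $\hat e=n+Ma(t_1)e$ and $e^+=\hat e/|\hat e|$. Then
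$$\hat w=\hat F\hat e=Fn+M(a(t_1)-a)w,\qquad\hat c=Mc\,(1+o(1)).$$
Let $\hat a$ be the model wave with $\hat\eta(T_0)=1$ and $\hat\eta'(T_0)=0$. It is positive by (4.3). Its equation becomes $(\mathsf m\hat a_\tau)_\tau=\mathsf k\hat a$, where
$$\mathsf m=\frac{|\hat w|^2}{S^2|w(t_1)|^2}=(1+o(1))(S^{-2}+q^2),\qquad\mathsf k=\frac{\Delta^2\hat c\,\hat w_2}{S^2|w(t_1)|^2}=\nu-qq_{\tau\tau}+o(1).$$
The last error is small in $C^1[0,1]$.

The function $qq_{\tau\tau}=6\tau^2(3-\tau)(1-\tau)$ is strictly log-concave on $(0,1)$ and vanishes at both ends. Let $\nu_m$ be its maximum. For $\nu$ in a compact subset of $(0,\nu_m)$, the function $\mathsf k$ has exactly two zeros. The larger one, $\tau_2$, depends continuously on $\nu$, and $\mathsf k_\tau(\tau_2)\gtrsim1$. Fix $\nu_->0$ so small that $\int_0^{\tau_2}\mathsf k\,d\tau$ has a negative limit at $\nu=\nu_-$.

Now let $\nu\in[\nu_-,\nu_m]$. The function $R=\mathsf m\hat a_\tau/\hat a$ solves $R_\tau=\mathsf k-R^2/\mathsf m$. Since $a'(t_1)=0$, (4.3) gives $R(0)\ge-S^{-2}$. Fix $\tau_0>0$ with $\mathsf k\ge\nu_-/2$ on $[0,\tau_0]$.

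On this interval, for a small constant $c_2$, we have $(R-c_2\tau^2)_\tau\ge\nu_-/4$ whenever $-S^{-2}\le R\le c_2\tau^2$. Also, if $\tau\ge S^{-1/2}$, then $R_\tau\le C-R^2/(C\tau^4)$ on $[\tau/2,\tau]$. These two comparisons give
$$c_2\tau^2\le R\le C\tau^2,\qquad\text{hence}\qquad\hat a_\tau/\hat a\asymp\tau^{-2},\qquad\text{for }S^{-1/2}\le\tau\le\tau_0. \tag{4.4}$$

At $\nu=\nu_-$, integrating $R_\tau\le\mathsf k$ from $S^{-1/2}$ gives $-R(\tau_2)\gtrsim1$. On $[\tau_0,1]$ we have $R_\tau\ge-(\nu_m-\nu)-o(1)-CR^2$. So $R(\tau_2)\gtrsim1$ for a fixed $\nu_+<\nu_m$ close to $\nu_m$. By continuity we can choose $\nu\in(\nu_-,\nu_+)$ with
$$\hat a'/\hat a=-(\delta^+)^2\quad\text{at }\tau=\tau_2 .$$
Since $R_\tau\le C$, this choice has $|R|\le C$ on $[\tau_0,\tau_2]$.

Let $\tau_\flat=\delta^{1/3}$. By (4.4), $\hat a$ grows by a factor of at least $\exp(\delta^{-1/3}/C)$ across each of $[\tau_\flat/2,\tau_\flat]$ and $[\tau_\flat,2\tau_\flat]$. On $[\tau_\flat,\tau_2]$,
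$$|\hat a'/\hat a|\le\delta^{-1+o(1)}\tau^{-2},\qquad|\hat w\wedge\hat w'|\le\delta^{-2+o(1)},\qquad|\hat c\hat w_1|\ge\delta^{-5+o(1)}\tau^2 .$$
So the second inequality of (C3) holds there, with a factor $\delta^{1/2}$ to spare.

*Step 4: the true wave.* The coefficients $Q$ of the true wave and of the model differ by at most $\delta^{-C}/P$. Subtracting the Riccati equations gives
$$(b^+-\hat b)'=Q^+-\hat Q-(b^++\hat b)(b^+-\hat b).$$
By (4.3) and the growth across $[\tau_\flat/2,\tau_\flat]$,
$$|b^+-\hat b|\le\delta^{-C}/P+\exp(-\delta^{-1/4})\qquad\text{for }\tau\ge\tau_\flat .$$
The simple zero $\tau_2$ of $\hat w_2$ moves by at most $\delta^{-C}/P$; call the new time $t_*^+$. Also $|b^+|+|(b^+)'|\le\delta^{-C}$ throughout, by (4.1) and (4.3). All these errors are $o((\delta^+)^2)$.

Normalize $a^+(t_*^+)=1$. Then (C2) and the second half of (C3) hold. The remaining claims follow from (4.3), the growth across $[\tau_\flat,2\tau_\flat]$, the bounds $\delta^C\le|w^+|\le\delta^{-C}$, and $\delta^{-C}\le\exp(|\log\delta^+|^{2/3})$. ∎

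We insert $\delta$-critical waves using $0\le\chi\le1=\chi(0)$ and $-\delta^{10}\le f\le1=f(0)$. A narrow bump, with its mean subtracted and then normalized, gives such an $f$. It satisfies hypothesis 3 of Proposition 3.1 once $P\ge\delta^{-C}$.

## 5. The dispersing solution

Fix $s$, and let $T\in4\pi\mathbb N$ tend to infinity. From now on $o(1)$ refers to this limit. Constants in $O(\cdot)$ and $\lesssim$ may depend on fixed parameters, but not on $T$. Put
$$A=\Gamma T^{-1/2}\log T,\qquad\Gamma=10C_0C_1s^2,\qquad\mu_0(t)=A(1+t)^{-1/2},\qquad e^{(1)}=(\tfrac{\sqrt3}2,\tfrac12).$$
Take $\beta=T^{-1/2}\log^2T$ for part (a) of the theorem, and $\beta=10^{-2}$ for part (b). A function of time is *negligible* if it is $o(1)$ in $L^1\cap L^\infty[0,T]$.

**Proposition 5.1.** *There is a state $Z_0$ on $[0,T]$ of size at most $T^2$, with residual $O(T^{-n})$ for every $n$, such that:*

*(a) its data are Schwartz, $O(A\beta^{1/2})$ in $H^s$, and $O(A\beta^{-s})$ in $\Sigma^s$;*

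*(b) $F-I$ and $\nabla\rho_0$ are $O(T^{-1/5})$ in $C^2_tL^\infty$;*

*(c) $\|\mathcal S(t,t')\|\le2\exp(\frac12\int_{t'}^t\mu_0)$ for $t'\le t$;*

*(d) for some direction $e=e^{(1)}+O(T^{-1/5})$, the functions $c+\frac12$ and $w-e^{(1)}-\frac{\sqrt3}2\mu_0\sin t\;\mathbf j$ are negligible.*

*Proof. Step 1: a linear wave.* Let $\chi_0$ be smooth, even and supported in $[-1,1]$, with $0\le\chi_0\le1=\chi_0(0)$. Let $h(z)$ be an odd Schwartz function such that $h_z$ has a nonnegative Fourier transform supported in $1\le|\lambda|\le1.01$, and $h_z(0)=(2\pi)^{-1/2}$. With $m_\theta=(\cos\theta,\sin\theta)$, the field
$$U^{(1)}=A\int\chi_0(\theta/\beta)\,h(m_\theta\cdot x)\Big(m_\theta^\perp\cos(t\cos\theta+\tfrac\pi4),\ \sin(t\cos\theta+\tfrac\pi4)\Big)d\theta$$
solves the linear equation $\partial_tU=\mathcal LU:=(-\mathbb P(\rho\mathbf j),u_2)$. Its Fourier transform is smooth and supported within $0.03$ of $(\pm1,0)$. Its data satisfy (a).

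We claim that
$$|U^{(1)}|\lesssim A\min\big(|x|^{-1},\langle t\rangle^{-1/2}\langle x_1\rangle^{-1/2}\big),\qquad|u_1^{(1)}|+|\partial_2U^{(1)}|\lesssim A\langle t\rangle^{-1}. \tag{5.1}$$
The same bounds hold for all derivatives, and for the time primitive obtained by dividing by $\cos\theta$ and shifting the phase.

The bound by $|x|^{-1}$ follows from the decay of $h$. The amplitude has uniformly bounded variation in $\theta$. So van der Corput's lemma gives the decay $\langle t\rangle^{-1/2}$, and integration by parts gives $\langle t\rangle^{-1}$ when a factor $\sin\theta$ is present.

The remaining case is $t,|x_1|\ge1$ and $|x|\le\frac14\sqrt{t|x_1|}$. Put $\theta_0=\sqrt{|x_1|/t}$. On $|\theta|\le\theta_0$ we have $|m_\theta\cdot x|\ge|x_1|/2$, so this range contributes $O(A\theta_0/|x_1|)$. The other range contributes $O(A/(t\theta_0))$. This proves (5.1).

For $t\ge\beta^{-2}$ we have the sharper bound
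$$|\partial_1(u_2^{(1)}+i\rho^{(1)})|\le A\big(t^{-1/2}+O(t^{-2/3}+(t\beta)^{-1})\big). \tag{5.2}$$
At $x=0$ this quantity equals $At^{-1/2}e^{it}$ up to the same error.

For $|x|\ge t^{2/3}$, (5.2) follows from (5.1). Otherwise, write $h_z$ as a positive superposition of exponentials $e^{i\lambda z}$. The phase becomes $\tilde t\cos(\theta-\tilde\theta)$ with $\tilde t=t+O(t^{2/3})$. Replacing the factors $\cos\theta$ in the amplitude by $1$ costs $O(1/t)$. Replacing $\chi_0(\theta/\beta)$ by $\chi_0(\tilde\theta/\beta)$ on $|\theta-\tilde\theta|\le1$ costs $O(1/(t\beta))$, by one integration by parts. Stationary phase gives both claims.

By the choice of $\beta$, the error in (5.2) is negligible. So is the restriction of $\mu_0$ to $t\le\beta^{-2}$.

*Step 2: the nonlinear solution.* On $[0,T]$ let $\|U\|_{S^l}=\|U(0)\|_{H^l}+\|(\partial_t-\mathcal L)U\|_{L^1_tH^l}$. For $|\alpha|\le l$,
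$$\|\partial^\alpha U\|_{L^\infty_tH^2\cap L^4_tL^\infty}+\sup_{x_1}\|\partial^\alpha(u_1,\partial_2U)\|_{L^2_{t,x_2}}\lesssim\|U\|_{S^{l+2}}. \tag{5.3}$$
By Duhamel's formula it suffices to check this for free waves, whose dispersion relation is $\pm\xi_1/|\xi|$. The $L^4_tL^\infty$ bound follows from the Strichartz estimate
$$\|e^{itD_1/|D|}P_kf\|_{L^4_tL^\infty_x}\lesssim2^k\|P_kf\|_{L^2}$$
of [JK, §3], where $P_k$ is a Littlewood–Paley projection. The last bound in (5.3) is Kato smoothing. It follows from Plancherel in $(t,x_2)$, since $\partial_{\xi_1}(\xi_1/|\xi|)=\xi_2^2/|\xi|^3$, and both $u_1$ and $\partial_2U$ carry a factor $\xi_2/|\xi|$.

Let $\mathcal B(U,\tilde U)$ denote $u_1\partial_1\tilde U+u_2\partial_2\tilde U$ with its velocity part projected. By (5.3),
$$\|\mathcal B(U,\tilde U)\|_{L^1H^l}\lesssim T^{3/4}\|U\|_{S^{l+3}}\|\tilde U\|_{S^{l+3}}.$$
When one argument is $U^{(1)}$, we have the better bound
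$$\|\mathcal B(U^{(1)},U)\|_{L^1H^l}+\|\mathcal B(U,U^{(1)})\|_{L^1H^l}\lesssim A\log T\,\|U\|_{S^{l+3}} .$$
Indeed, the terms containing $u_1^{(1)}$ or $\partial_2U^{(1)}$ decay like $\langle t\rangle^{-1}$. In the other terms, use (5.1), Kato smoothing and Cauchy–Schwarz on $|x_1|\le T$, and use (5.1) alone on $|x_1|\ge T$.

For $n\ge2$ let $U^{(n)}$ have zero data and solve
$$(\partial_t-\mathcal L)U^{(n)}=-\sum_{i+j=n}\mathcal B(U^{(i)},U^{(j)}).$$
Induction gives, for all $l$,
$$\|U^{(n)}\|_{S^l}\lesssim T^{-3/4-n/10}\qquad(n\ge2). \tag{5.4}$$

The sum of the first $N$ terms solves (1.1) with an error $O(T^{-N/10})$ in $L^1H^l$. For large $T$, its $L^1W^{l+1,\infty}$ norm is at most $C_l\Gamma\log T$, with $C_l$ independent of $N$. So the $H^l$ energy estimate for the difference loses only a fixed power of $T$. Taking $N$ large, we find that the exact solution $U$ with data $U^{(1)}(0)$ exists on $[0,T]$. It agrees with the expansion to any prescribed order in $1/T$. In particular,
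$$\|U-U^{(1)}\|_{L^1W^{l,\infty}}\lesssim T^{-1/5},\qquad\|U-U^{(1)}\|_{L^\infty H^l}\lesssim T^{-0.95}. \tag{5.5}$$

*Step 3: the state.* Let $X$ be the flow of $u$, and let $\Xi$ be the time primitive of $u^{(1)}$ from Step 1. Then
$$(X-\Xi(t,X))'=(u-u^{(1)}-u\cdot\nabla\Xi)(t,X).$$
The field on the right is $O(T^{-1/5})$ in $L^1W^{l,\infty}$. Hence $X-y=O(T^{-1/5})$ in every $W^{l,\infty}$, and $u\circ X$ is bounded in every $C^1_tH^l$.

Let $V$ be the restriction of $u\circ X$ to frequencies $|\xi|\le T$. The truncation changes it by $O(T^{-n})$ for every $n$. This gives the size, the residual and (b).

In (2.5), all coefficients except $\partial_1u_2^{(1)}$ and $\partial_1\rho^{(1)}$ are negligible. Moreover,
$$|v_1(v_2\partial_1u_2+\vartheta\partial_1\rho)|\le\tfrac12|\partial_1(u_2+i\rho)|\,(|v|^2+\vartheta^2).$$
So (5.2) gives (c).

*Step 4: no detuning.* The solution is odd, so the origin is a fixed particle. We work at $x=0$ with the exact solution. There $w'=\nabla u\,w$ and $c=w\cdot\nabla(\rho-x_2)$.

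Put $\nu=1-\partial_2\rho$. Choose $w$ by the conditions $c=-\frac12$ and $(w_1/\nu)(T)=\frac{\sqrt3}2$. The transport equation gives $\nu'=\nu\,\partial_1u_1+\partial_2u_1\,\partial_1\rho$, and therefore
$$(w_1/\nu)'=\frac{\partial_2u_1}{2\nu^2},\qquad \nu w_2=\tfrac12+w_1\partial_1\rho. \tag{5.6}$$

The reflection $U\mapsto(-u_1,u_2,\rho)(-x_1,x_2)$ is a symmetry of (1.1), and it multiplies $U^{(n)}$ by $(-1)^n$. So at the origin $\partial_2u_1^{(n)}=0$ for even $n$, and $\partial_2\rho^{(n)}=0$ for odd $n$.

For $n=3,5,7,9$, the spectrum of $U^{(n)}$ lies in $|\xi_1|\ge\frac12$. We can then integrate $\partial_2u_1^{(n)}=-\partial_2^2\partial_1^{-1}u_2^{(n)}$ in time using the density equation. By (5.4) the result is $O(T^{-1.05})$. The terms with $n\ge11$ are $O(T^{-1.1})$ in $L^1_tW^{1,\infty}$. Together with (5.1), this gives
$$|\partial_2u_1|+\Big|\int_t^T\partial_2u_1\Big|\lesssim A\langle t\rangle^{-1}+T^{-1.05}.$$

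By (5.5), $\nu-1$ is $O(T^{-0.95})$ in $L^\infty_t$ and $O(T^{-1/5})$ in $L^1_t$. Hence $\int_0^T|\partial_2u_1||\nu^{-2}-1|\lesssim T^{-5/4}$. By (5.6), $w_1-\frac{\sqrt3}2$ is negligible and is $O(T^{-1/5})$. The second identity in (5.6), with (5.2) at $x=0$, gives (d). ∎

## 6. Two parametric resonances

Let $\omega\in\{\frac12,\frac14\}$. Let $d,n,e$ be unit vectors with $d_2=2\omega$, $n\perp d$ and $e_2=\omega$. Put
$$\gamma_*=\tfrac\omega2\,|n\cdot e|\,(1+d\cdot e)>0 .$$

**Lemma 6.1.** *Let $0\le\epsilon\le\epsilon'\ll1$ and $0<\mu(t)\le\epsilon'$. Suppose that on some interval*
$$|w-e-\mu\sin(2\omega t+\varphi)(n\cdot e)d|+|c+\omega|+\mu^2+|\mu'|\le\epsilon\mu+\mathcal E,\qquad\|\mathcal E\|_{L^1\cap L^\infty}\le\epsilon'.$$
*Then (3.1) has a solution such that $\zeta=\omega a-ip$ satisfies, with absolute constants,*
$$\arg\zeta=\omega t+\varphi_1+O(\epsilon'),\qquad\log\frac{|\zeta(t)|}{|\zeta(t')|}=(\gamma_*+O(\epsilon))\int_{t'}^t\mu+O(\epsilon').$$
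*The constant $\varphi_1$ is $0$ if $\varphi=0$ and $n\cdot e>0$. The initial value of $\zeta$ does not depend on $(w,c)$.*

*Proof.* Shift time so that $\varphi=0$ and $n\cdot e>0$. Expanding $|w|^2$ and $cw_2$ gives
$$\zeta'=i\omega\zeta+i\omega\mu\sin(2\omega t)(n\cdot e)\big[(1-d\cdot e)\zeta+(1+d\cdot e)\bar\zeta\big]+O(\epsilon\mu+\mathcal E)|\zeta|.$$
In the equation for $\zeta_1=e^{-i\omega t}\zeta$, the terms of order $\mu$ are $\gamma_*\mu\bar\zeta_1+\mu\,\Omega(t)\zeta_1$. Here $\Omega$ is real-linear and periodic with mean zero. The substitution $\zeta_1=(1+\mu\int\Omega)\zeta_2$ removes the second term.

With $\Theta=\arg\zeta_2$, we obtain
$$\Theta'=-\gamma_*\mu\sin2\Theta+O(\epsilon\mu+\mathcal E),\qquad(\log|\zeta_2|)'=\gamma_*\mu\cos2\Theta+O(\epsilon\mu+\mathcal E).$$
Start from $\Theta=0$. The first equation gives $\Theta=O(\epsilon')$ and $\int_{t'}^t\mu|\Theta|=O(\epsilon\int_{t'}^t\mu+\epsilon')$. The second equation then gives the claim. ∎

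**The first wave.** Apply the lemma to Proposition 5.1(d), with $\omega=\frac12$, $d=\mathbf j$, $\epsilon=0$ and $\epsilon'=o(1)$. Here $\gamma_*=\frac{3\sqrt3}{16}$. For a small constant $\mu_*$, we get a wave $a_1$ with
$$(a_1,2a_1')=\mu(t)\big((\cos\tfrac t2,-\sin\tfrac t2)+o(1)\big),\qquad\mu(t):=\mu_*\exp\Big(-\tfrac{3\sqrt3}{16}\int_t^T\mu_0\Big).$$

Since $2\cdot\frac{3\sqrt3}{16}>\frac12$, Proposition 5.1(c) allows us to use Lemma 2.1(a) with $\bar g=(\mu/\mu_*)^2$. Also $T^{-\Gamma}\le\mu(0)\le T^{-\Gamma/2}$. So Proposition 3.1 applies with $P_1=T^{2C_1}$ and any fixed profiles satisfying $|\chi|,|f|\le1=\chi(0)=f(0)$.

From now on $d=e^{(1)}$, and $n$ is a unit normal to $d$. The new state $Z_1$ has
$$F_1=I+\phi_1a_1\,d\otimes n+O(T^{-1/5})\quad\text{in }C^2_tL^\infty. \tag{6.1}$$

Now set $\omega=\frac14$. Of the two unit vectors with $e_2=\frac14$, let $e$ be one that maximizes $\gamma_*$. Put $\gamma=\gamma_*\mu$ and $G=\int_0^T\gamma$. Since $\mu'/\mu$ is decreasing and varies by a bounded factor on $[T/2,T]$,
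$$G\asymp T/\log T,\qquad\int_0^t\mu\le CG\,\mu(t)/\mu_* . \tag{6.2}$$

**Lemma 6.2.** *For small $\mu_*$ and suitable profiles of the first wave, all independent of $T$, the following holds. Suppose a state satisfies (6.1) and $\nabla\rho_0=O(T^{-1/5})$ on $[t',t]$. Then*
$$\|\mathcal S(t,t')\|\le\exp\Big(\tfrac32\int_{t'}^t\gamma+O(T^{4/5})\Big).$$

*Proof.* Shift time so that $a_1\approx\mu\sin\frac t2$, and write $W=(v,\vartheta)$. Up to an error $(o(\mu)+O(T^{-1/5}))|W|^2$, the integrand in (2.5) is $\mu\phi_1\mathcal Q_t(W)$, where
$$\mathcal Q_t=\tfrac12(v\cdot n)\big(v\cdot d\,\cos\tfrac t2+\vartheta\sin\tfrac t2\big).$$

At frequency $\xi$, let $\hat e=\pm\xi^\perp/|\xi|$ with $\hat e_2\ge0$. The free flow is a real rotation, with orbits $(v,\vartheta)=(\hat e\cos\Theta,\sin\Theta)$ and $\Theta'=\hat e_2$. Along such an orbit,
$$\mathcal Q_t=\tfrac18(n\cdot\hat e)(1+d\cdot\hat e)\cos(2\Theta-\tfrac t2)+\text{terms of frequency at least }\tfrac12 .$$
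Only $\hat e_2$ close to $\frac14$ contributes to long time averages. So there is a fixed length $\tau_1$ such that, on every interval of that length, the average of $\int\mathcal Q_t(e^{t\mathcal L}W)\,dy$ is a quadratic form of norm at most $\frac54\gamma_*$.

By the theorem of Coifman, Rochberg and Weiss [CRW], $\|[b,\mathbb P]\|_{L^2\to L^2}\le C\|b\|_{\rm BMO}$. By scale invariance,
$$\|[\phi_1,\mathbb P]\|\le C\epsilon,\qquad\epsilon:=\|\chi\|_{\rm BMO}+\|f\|_{\rm BMO}.$$
We can make $\epsilon$ as small as we wish. For $\chi$, mollify $\min\big(1,\epsilon_0\log^+\frac1{2|y|}\big)$ with $\epsilon_0$ small. For $f$, do the same on $\mathbb T$, subtract the mean and normalize.

Commuting $\phi_1$ through $\mathbb P$ and the free flow over a time $\tau_1$ costs $O(\epsilon)$. Since $|\phi_1|\le1$, the averaged form with the factor $\phi_1$ has norm at most $\frac54\gamma_*+O(\epsilon)$. Over the same time, the solution of (2.4) differs from a free wave by $O(\mu_*)\|W\|_{L^2}$.

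Thus on an interval of length $\tau_1$, the quantity $\log\|W\|_{L^2}$ increases by at most
$$\big(\tfrac54\gamma_*+O(\epsilon+\mu_*)+o(1)\big)\textstyle\int\mu+O(T^{-1/5}).$$
Choose $\epsilon$ and $\mu_*$ small, and sum over intervals. ∎

Fix $\mu_*$ small, and fix the profiles. Then fix $\kappa>0$ small, depending on $s$.

**Lemma 6.3.** *Let $|\tilde e-e|\le\kappa\mu_*^2$. Suppose that for some $D$ independent of $T$,*
$$|w-F_1(t,0)\tilde e|+|c+\tilde e_2|\le De^{-(T-t)/D}+DT^{-1/5}\qquad(0\le t\le T-D).$$
*Then there are $D'$ independent of $T$, and a solution of (3.1) depending continuously on $(w,c)$, such that $\mathsf a(T-D')=1$ and, for $t'\le t\le T-D'$,*
$$\mathsf a(t')\le e^{C\kappa G}\mathsf a(t),\qquad\mathsf a(t)\le e^{C\kappa G-\frac34\int_t^T\gamma},\qquad\mathsf a(t)\le D'e^{-(T-t)/D'}+e^{-G/2}.$$

*Proof.* Define $t_0$ by $\mu(t_0)=\kappa\mu_*$. For large $D'$, Lemma 6.1 applies on $[t_0,T-D']$ with $\epsilon=\epsilon'=C\mu_*$. It gives growth at a rate of at least $\frac34\gamma\ge\frac34\gamma_*\kappa\mu_*$, up to a bounded factor.

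On $[0,t_0]$, the energy $\tilde e_2^2a^2+p^2/|\tilde e|^2$ changes by a factor of at most $\exp(C\int_0^{t_0}\mu+O(T^{4/5}))$. By (6.2) this is at most $e^{C\kappa G}$. ∎

We call these solutions, and their multiples, *pumped*. Put $P_j=\exp(\kappa^{1/j}G)$ for $j=2,3,4$.

**Corollary 6.4.** *Let $j\in\{2,3,4\}$, and let $Z_{j-1}$ come from Proposition 3.1 with parameter $P_{j-1}$. Restrict it to $[0,t_*]$, where $t_*=T-O(1)$. Suppose that it satisfies the hypotheses of Lemma 6.2 for $t\le T-\log^2T$, and that $\|F\|_{C^2_tL^\infty}\le T^{o(1)}$ throughout.*

*Then Proposition 3.1 applies, with parameter $P_j$, to every pumped wave satisfying $|m|\mathsf a\le e^{\sqrt T}$ and $\mathsf a(t')\le e^{\sqrt T}\mathsf a(t)$ for $T-D'\le t'\le t\le t_*$.*

*Proof.* Take $\bar g=\exp(-\frac32\int_t^T\gamma)$. Lemma 6.2, with Gronwall's inequality on the last interval, gives $\|\mathcal S(t,t')\|\le e^{T^{0.9}}\bar g(t)/\bar g(t')$.

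Apply Lemma 2.1(a) with $N=e^{T^{0.9}}+P_{j-1}^{C_0s}$. For small $\kappa$ we have $N^{C_1}\le P_j$. The residual is at most $e^{-T^2}$, which is small enough. The conditions on $\mathsf a$ follow from Lemma 6.3, since $e^{C\kappa G+2\sqrt T}\le P_j$ and $e^{\sqrt T-G/2}\le P_j^{-C_0s^2}$. ∎

## 7. Reaching a critical wave

It suffices to prove the theorem along a subsequence of any given sequence $T\to\infty$, so we pass to subsequences freely. In this section time is shifted so that $T$ becomes $0$. Put
$$\delta_3=\exp(-(\log T)^{3/4}),\qquad\delta_{j+1}=\exp(-\log^2\delta_j).$$

By (6.1), $F_1(t,0)\to F_\infty=I+\mu_*\cos(\frac t2)\,d\otimes n$ in $C^2_{\rm loc}$.

Suppose the coefficients $(w,c)$ of a pumped wave converge locally on an interval $(-\infty,t')$, and the limit $w$ does not vanish. By Lemma 6.3, the normalized wave then converges along a subsequence to a nonzero solution that decays exponentially at $-\infty$. We call such a solution *ancient*. Since the Wronskian is constant, it is unique up to a factor.

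We shall also use an elementary identity. If $a$ solves (3.1) for $(w,c)$, then, as long as $a<\alpha$,
$$\tilde a=\frac a{1-a/\alpha}\quad\text{solves (3.1) for }\big((1-a/\alpha)w,\ c\big),\qquad\text{with }\tilde p=p,\ \ \tilde\eta=\eta. \tag{7.1}$$

**The second wave.** Let $a_2$ be the pumped wave of $Z_1$ in direction $e$. Let $a$ be its ancient limit, for $w=F_\infty e$ and $c=-\frac14$. Since $w_2\approx\frac14$, Sturm comparison shows that $a$ changes sign on every long interval.

So there is $t_1\le-1$ with $a'(t_1)=0$, $a(t_1)>0$ and $a<a(t_1)$ on $(-\infty,t_1)$. Normalize $a(t_1)=1$. By (3.1), $a''(t_1)<0$. Choose $t'<t''<t_1$ and $\alpha_0$ such that
$$a,a'>0\ \text{ on }[t',t_1),\qquad\max_{t\le t'}a<a(t'')<\alpha_0<1 .$$

Define $n_*$ by $F_\infty(t_1)n_*=\pm w(t_1)^\perp$, with the sign that makes the second component positive. Put $l^2=|w_1(t_1)|/w_2(t_1)$. This number is close to $\sqrt{15}$.

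For a large constant $M$, define $m$ by $m\cdot e=0$ and $m\cdot n_*=-M$. Insert $a_2$ by Corollary 6.4, with the profiles of the first wave. This gives $Z_2$.

**Lemma 7.1.** *For a suitable fixed $M$, the state $Z_2$ has a pumped wave $a_3$, in a unit direction within $\frac12\kappa\mu_*^2$ of $e$, and there is a time $t_*\in(t'',t_1)$, such that*
$$w_2(t_*)=0,\qquad cw_2'(t_*)\gtrsim1,\qquad a_3(t_*)=1,\qquad a_3'(t_*)=-\delta_3^2 .$$
*Here $w,c$ are the coefficients of $a_3$. In the limit $T\to\infty$, we have $a_3>0$ on $[t',t_*]$ and $a_3<1$ on $(-\infty,t_*)$.*

*Proof.* We first work with the limits as $T\to\infty$, and let $w,c$ denote the coefficients of $a$. Let $\sigma_0$ be slightly larger than $l^2$, and put $\alpha_1=1-\sigma_0/M$. For $\alpha\in[\alpha_0,\alpha_1]$, consider the direction $\tilde e=e+n_*/(M\alpha)$. Its coefficients are
$$\tilde w=(1-a/\alpha)w+\frac{F_\infty n_*}{M\alpha},\qquad\tilde c=-\tfrac14+O(1/M).$$

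Lemma 6.3 applies uniformly in $M$ and $\alpha$. So as $M\to\infty$, the normalized ancient solution $\tilde a$ converges to (7.1), locally uniformly before $a$ reaches $\alpha$ and with uniform decay at $-\infty$. In particular $\tilde a,\tilde p>0$ at $t'$, and
$$\sup_{t\le t'}\tilde a<\tilde a(t''). \tag{7.2}$$

Consider the function
$$M\alpha\,\tilde w_2/w_2=M(\alpha-a)+(F_\infty n_*)_2/w_2 .$$
For a large fixed $D$, its derivative is negative on $[t',t_1-D/M]$. It is positive at $t''$. At the right endpoint it is at most $l^2-\sigma_0+O(1/M)<0$. So it has exactly one zero $t_*(\alpha)$ in this interval, and $\tilde c\tilde w_2'>0$ there.

On $[t',t_*)$ we have $\tilde c\tilde w_2<0$. So the angle $\arg(\tilde a+i\tilde p)$, which starts in $(0,\frac\pi2)$, is strictly decreasing. Let $\Theta(\alpha)$ be its value at $t_*$. We claim that, for large $M$,
$$\Theta(\alpha_0)>0>\Theta(\alpha_1).$$

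For $\alpha=\alpha_0$, let $t_c\in(t'',t_1)$ satisfy $a(t_c)=\alpha_0$. Then $t_*=t_c+O(1/M)$, and $|\tilde w|\asymp|t-t_c|+1/M$ near $t_c$. Fix a small $\epsilon>0$ and work on $[t_c-\epsilon,t_*]$. As long as $\tilde p>0$, it decreases. Integrating $\tilde a'=\tilde p/|\tilde w|^2$ then gives $\tilde a\lesssim1/|\tilde w|$. Hence $|\tilde p'|\lesssim1$, uniformly in $\epsilon$ and in large $M$. Since $\tilde p(t_c-\epsilon)\to p(t_c-\epsilon)$ and $p(t_c)>0$, the function $\tilde p$ stays positive. Thus $\Theta(\alpha_0)>0$.

For $\alpha=\alpha_1$, suppose that $\Theta\ge0$ for arbitrarily large $M$. Then $\tilde a>0$ on $[t',t_*]$ and $\tilde p(t_*)\ge0$. For every Lipschitz $\varphi$ with $\varphi(t')=0$,
$$\int_{t'}^{t_*}\big(|\tilde w|^2\varphi'^2+\tilde c\tilde w_2\varphi^2\big)=\int_{t'}^{t_*}|\tilde w|^2\tilde a^2\big((\varphi/\tilde a)'\big)^2+\frac{\tilde p\,\varphi^2}{\tilde a}(t_*)\ge0 .$$
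Put $t=t_1+\tau\sqrt{2/(M|a''(t_1)|)}$ and $\sigma=\tau^2-\sigma_0$. Letting $M\to\infty$ gives
$$\int_{-\infty}^{-\sqrt{\sigma_0-l^2}}\big[(1+\sigma^2)\varphi_\tau^2-2(\sigma+l^2)\varphi^2\big]d\tau\ge0$$
for all $\varphi$ that vanish near $-\infty$.

But for $\sigma_0=l^2$ and $\varphi=\min(1,l^2/\tau^2)$, this integral equals $\frac4{5l}-\frac8{15}l^3<0$. It stays negative after cutting $\varphi$ off far away and increasing $\sigma_0$ slightly. We fix $\sigma_0$ in this way and obtain a contradiction. The claim follows.

Now fix $M$. The simple zero and the two strict inequalities persist for large finite $T$. By continuity, we can choose $\alpha$ with
$$\Theta(\alpha)=-\arctan\big(\delta_3^2|\tilde w(t_*)|^2\big).$$
Normalizing the corresponding wave gives $a_3$. Along a subsequence $\alpha$ converges, and $\Theta=0$ in the limit. So the limit wave is positive and strictly increasing on $[t',t_*]$. With (7.2), this proves the last statement. ∎

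**The third wave.** Choose $K\ge2$, independent of $T$, so that $H\le K/2$ everywhere for $Z_2$, and so that the limit wave satisfies $|\eta_3'|<\sqrt K\eta_3$ on $[t',t_*]$.

Then choose $T_0<t_*$ at a small fixed distance from $t_*$, less than $1/(10\sqrt K)$. At $t_*$ we have $a_3'\to0$, while $cw_1$ stays away from $0$. So (C3) holds with $t_\flat=T_0$ if the distance is small enough. Thus $a_3$ is $\delta_3$-critical at $t_*^3:=t_*$.

Insert $a_3$ by Corollary 6.4, with the vector $m$ of Proposition 4.1 and the profiles described after it. This gives $Z_3$. Since $|m|\le\delta_3^{-5}=T^{o(1)}$, the decay in Lemma 6.3 shows that $Z_3$ also satisfies the hypotheses of Corollary 6.4.

**The fourth wave.** Let $e^{(3)}$ and $w^{(3)}$ denote the direction and the vector $w$ of $a_3$. By Step 3 of Proposition 4.1, the next direction $e^+$ is $e^{(3)}+o(1)$ up to sign. After rescaling, its vector $w$ satisfies the hypothesis of Lemma 6.3 and converges in $C^2_{\rm loc}$ to $(1-a_3)w^{(3)}$. By Lemma 7.1, this limit does not vanish before $t_*$.

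Let $a_4$ be the pumped wave in this direction. By (7.1), a multiple of $\eta_4$ converges to $\eta_3$ in $C^1_{\rm loc}$ before $t_*$. So $a_4$, taken with the appropriate sign, is admissible.

By Proposition 4.1, after normalization $a_4$ is $\delta_4$-critical at some $t_*^4<t_*^3$. By the convergence just proved and Lemma 6.3,
$$\mathsf a_4(t)\lesssim\mathsf a_4(T_0)\le\exp(-\delta_3^{-1/4})\qquad(t\le T_0). \tag{7.3}$$
Since $\delta_4^{-C}\le e^{\sqrt T}$, Corollary 6.4 applies once more, with the vector $m$ of Proposition 4.1. This gives $Z_4$.

## 8. The cascade and the proof of the theorem

We return to the original time. Put $s_j=s$ for $j\le4$. For $j\ge5$, put $s_j=s+j$ and $P_j=\exp(\delta_{j-1}^{-1/10})$. Since $\delta_4=\exp(-(\log T)^{3/2})$, for large $T$ we have
$$P_j\ge\delta_{j+1}^{-3}\quad(j\ge3),\qquad s_{j+1}^2\big(T^2+\log P_j+|\log\delta_{j+1}|\big)\le\delta_j^{-1/20}\quad(j\ge4). \tag{8.1}$$

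We construct states $Z_j$ on $[0,t_*^j]$, with $T_0<t_*^{j+1}<t_*^j<T$. Each $Z_j$ is obtained by inserting a $\delta_j$-critical wave as in Proposition 4.1, with parameters $(P_j,s_j)$. We maintain, for $j\ge4$,
$$H_j\le\frac K2+\sum_{i=3}^j\delta_i\ \text{ on }[T_0,t_*^j]\times\mathbb R^2,\qquad\|F_j-F_3\|_{C^2([0,T_0];L^\infty)}\le\sum_{i=4}^j\delta_i . \tag{8.2}$$
For $j=4$ this follows from Proposition 4.1(i) and (7.3).

Suppose $Z_j$ has been constructed. Take the wave of $Z_j$ in direction $e^+$ with $\eta'(T_0)=0$. By Proposition 4.1, a multiple $a_{j+1}$ of it is $\delta_{j+1}$-critical at some $t_*^{j+1}$. Restrict $Z_j$ to $[0,t_*^{j+1}]$. We check the hypotheses of Proposition 3.1.

On $[0,T_0]$, the coefficients of (3.1) and (2.4) are $T^{o(1)}$ uniformly in $j$, by (8.2). So both propagators are bounded there by $e^{T^2}$, in both time directions. Hence
$$|m|\,\mathsf a_{j+1}\le\delta_{j+1}^{-5}\exp\big(T^2-\delta_j^{-1/4}\big)\qquad\text{on }[0,T_0]. \tag{8.3}$$
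Together with Proposition 4.1(ii) and (8.1), this gives hypothesis 1.

By (3.2), outside the unit disc $|F_j-I|\le O(T^{-1/5})+\sum_iP_i^{-1}\le c_1$. So Lemma 2.1(b) applies with $N=e^{T^2}+P_j^{C_0s_j}$. By (8.1), we have $N^{C_1}\le P_{j+1}$, $|m|^2\mathsf a_{j+1}^2\le P_{j+1}$ and $e^{-P_j}\le P_{j+1}^{-C_0s_{j+1}}$. This gives hypothesis 2 with $\bar g=1$. Hypothesis 3 holds because $P_{j+1}\ge\delta_{j+1}^{-C}$.

We obtain $Z_{j+1}$. Proposition 4.1(i) and (8.3) give (8.2) for it, which closes the induction.

**The datum.** The data of $Z_j$ and $Z_{j-1}$ differ by at most $1/P_j$ in $\Sigma^{s_j}$. So they converge in the Schwartz class to a datum $U_0$ with divergence-free velocity. It lies within $2T^{-2}$ of the data of $Z_0$ in $\Sigma^s$.

**Blow-up.** Suppose that $T^*(U_0)>T$. Then the solution lies in $C([0,T];H^4)$.

Each $X_j(t)$ is a proper local diffeomorphism of $\mathbb R^2$, hence a diffeomorphism. Using the quantities of $Z_j$, define
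$$u^j=\big(V-F\mathcal R/\det F\big)\circ X^{-1},\qquad\rho^j=(\rho_0+Y_2)\circ X^{-1}.$$
By Piola's identity, $\operatorname{div}u^j=0$. The initial values of $(u^j,\rho^j)$ are the data of $Z_j$. Differentiating (2.1) gives
$$\mathbb PF^T\big(V'+(\rho_0+Y_2)\mathbf j\big)=\mathbb P\mathcal R' .$$
So $(u^j,\rho^j)$ solves (1.1) with forces whose $C_tH^3$ norms are at most $P_j^{Cs_j}e^{-P_j/2}$. This tends to zero.

The difference $W_j$ between $(u^j,\rho^j)$ and $U$ satisfies the standard energy estimate
$$\tfrac d{dt}\|W_j\|_{H^3}\le C\big(\|U\|_{H^4}+\|W_j\|_{H^3}\big)\|W_j\|_{H^3}+\|\text{forces}\|_{H^3}.$$
Therefore $\sup_{t\le t_*^j}\|W_j\|_{H^3}\to0$ as $j\to\infty$. It follows that $F_j'F_j^{-1}$ is bounded uniformly in $j$. By Gronwall's inequality, so is $F_j$.

However, (3.2), (C1), (C2) and $|m|\ge\delta_j^{-3}$ give $|F_j(t_*^j,0)|\ge\delta_j^{-2}\to\infty$. This contradiction proves $T^*(U_0)\le T$.

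Finally, Proposition 5.1(a) gives, for the two choices of $\beta$ respectively,
$$\|U_0\|_{H^s}\le C_sT^{-3/4}\log^2T,\qquad\|U_0\|_{\Sigma^s}\le C_sT^{-1/2}\log T .$$
Let $T$ be the largest element of $4\pi\mathbb N$ below $\varepsilon^{-4/3}|\log\varepsilon|^3$ in the first case, and below $\varepsilon^{-2}|\log\varepsilon|^3$ in the second. For small $\varepsilon$, the corresponding norm is at most $\varepsilon$. ∎

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, manuscript (2026).

[BFM] R. Bianchini, L. Franzoi, A. Maspero, *Nonlinear instability of internal waves in the two-dimensional Boussinesq equations*, arXiv:2612.05988.

[BHI] R. Bianchini, L. E. Hientzsch, F. Iandoli, SIAM J. Math. Anal. 56 (2024), 5915–5968.

[BM] R. Bianchini, L. Martínez-Zoroa, *Non existence of the stable 2D Boussinesq equations in $H^2$ via density-vorticity feedback*, arXiv:2609.38584.

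[BMP] R. Bianchini, A. Maspero, S. Pasquali, *Instabilities of internal gravity waves in the two-dimensional Boussinesq system*, arXiv:2507.10390.

[CH] J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I*, arXiv:2210.07191.

[CLM] D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force* (2025).

[CRW] R. Coifman, R. Rochberg, G. Weiss, *Factorization theorems for Hardy spaces in several variables*, Ann. of Math. 103 (1976).

[EP] T. Elgindi, F. Pasqualotto, *From instability to singularity formation in incompressible fluids*, preprint (2023).

[EW] T. Elgindi, K. Widmayer, SIAM J. Math. Anal. 47 (2015), 4672–4684.

[FV] S. Friedlander, M. Vishik, *Instability criteria for the flow of an inviscid incompressible fluid*, Phys. Rev. Lett. 66 (1991).

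[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[JK] C. Jurja, H. Ko, *The effect of linear stratification on the stability of a rest state in the 2D inviscid Boussinesq system*, arXiv preprint (2025).

[JW] C. Jurja, K. Widmayer, *Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation*, arXiv:2408.15154.

[LH] A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).

[Mi] R. Mied, *The occurrence of parametric instabilities in finite-amplitude internal gravity waves*, J. Fluid Mech. 78 (1976).

[N] A. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[O] OpenAI, *Finite time blowup for the Euler equation*, preprint (2026). See also the exposition by F. Zheng, arXiv:2610.02509.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press (1993).

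[SWZ] F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.
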